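# Learning mixtures of k product distributions: the exponent is Θ(k^{2/3})

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Moitra asked for the largest number of vectors in $\mathbb R^k$ such that every proper entrywise product sums to zero while the full product does not. The known bounds were $c\sqrt k$ and $k$. We show that the answer is $\Theta(k^{2/3})$. We then show that a weighted version of this number is, up to an additive absolute constant, the optimal exponent of $n$ for learning mixtures of $k$ product distributions on $\{0,1\}^n$ by statistical queries. For fixed $k$ and fixed small accuracy, this improves the best algorithm from $n^{O(k^2)}$ to $n^{O(k^{2/3})}$ and the best lower bound from $n^{\Omega(\sqrt k)}$ to $n^{\Omega(k^{2/3})}$.

## 1. Introduction

For $\mu\in[0,1]^n$, let $P_\mu$ be the product distribution on $\{0,1\}^n$ with mean $\mu$. A *$k$-mixture* is a distribution $\mathcal D=\sum_{j=1}^k w_jP_{\mu_j}$. The learning problem, which goes back to Kearns et al. [KMRRSS], is to output a distribution within total variation distance $\varepsilon$ of an unknown $k$-mixture. No separation of the components is assumed. A *statistical query* (SQ) of tolerance $\tau$ returns $\mathbb E_{\mathcal D}\phi$ up to error $\tau$, for a chosen $\phi:\{0,1\}^n\to[-1,1]$.

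### Previous results

Feldman, O'Donnell and Servedio [FOS] learn $k$-mixtures in time $(n/\varepsilon)^{O(k^3)}$. Chen and Moitra [CM] improved this to $O_k((n/\varepsilon)^{O(k^2)})$, and proved an SQ lower bound of $n^{\Omega(\sqrt k)}$ for $\varepsilon\le k^{-c\sqrt k}$. To my knowledge these are the best general bounds. If $2k-1$ unknown coordinates each separate all the components, Gordon, Jahn, Mazaheri, Rabani and Schulman [GJMRS] achieve dependence $n^{2k}$.

The lower bound rests on an extremal problem. Write $X_I=\prod_{i\in I}X_i$. Call real random variables $X_1,\dots,X_d$ a *system of order $d$* if
$$\mathbb E X_I=0\quad(\emptyset\ne I\subsetneq[d]),\qquad \mathbb E X_{[d]}\ne0 .$$
Let $m(k)$ be the largest order of a system on a probability space with at most $k$ atoms. Let $m_0(k)\le m(k)$ be the same quantity for the uniform measure on $k$ atoms. Chen and Moitra [CM, §1.4] asked for $m_0(k)$. They proved $m_0(k)\ge c\sqrt k$, noted the upper bound $k$, and wrote: "It is not clear what the correct answer ought to be."

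### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that
$$ck^{2/3}\le m_0(k)\le m(k)\le Ck^{2/3}.$$

In particular, a $k$-mixture whose coordinates are $Ck^{2/3}$-wise independent is a product distribution, and the exponent $2/3$ is sharp.

**Theorem 2.** For every $k$ there are a constant $C_k$ and an algorithm that learns any $k$-mixture to error $\varepsilon$, with probability at least $2/3$, in time
$$C_k\,\varepsilon^{-C_k}\,n^{m(k)+O(1)}.$$
Its output is a $k$-mixture. It uses only statistical queries of tolerance $\varepsilon^{C_k}/(C_kn^4)$, and it can be run with $C_k\varepsilon^{-C_k}n^{O(1)}$ samples. The $O(1)$ terms are absolute constants. Time counts real arithmetic operations, including square roots.

**Theorem 3.** For every $k$ there is $\varepsilon_k>0$ with the following property. If an algorithm learns $k$-mixtures to error $\varepsilon_k$ with probability at least $2/3$, using $Q$ statistical queries of tolerance $\tau$, then
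$$Q/\tau^2\ge\tfrac23\binom n{m(k)}-1 .$$
If $m(k)$ is replaced by a suitable $d=\Omega(k^{2/3})$, one can take $\varepsilon_k=k^{-O(k^{4/3})}$ for $k\ge2$.

Thus, for fixed $k$ and fixed $\varepsilon\le\varepsilon_k$, the optimal SQ cost $Q/\tau^2$ is $n^{m(k)+O(1)}=n^{\Theta(k^{2/3})}$. These results concern the exponent of $n$. The constant $C_k$ is not made explicit, and I claim no improvement in the exponent of $1/\varepsilon$.

### Method and credit

Section 3 has a parallel in the method of Gu and Xu [GX], building on Xu [X], for identifying latent class models. They translate the parameters in the matrix of entrywise products so that a multilinear moment identity contradicts the positivity of the class proportions. This needs fewer coordinates than rank arguments do.

Their translations annihilate latent classes. We use generic translations to build a multilinear polynomial that equals a positive multiple of a *square* on the latent classes, and then apply positivity in the same way.

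Lemma 3.1 is a form of rank concentration under shifts [ASS, AFGS]. The random sampling arguments follow Clarkson [Cl]. The use of maximum-volume bases and the reduction in Section 4 follow [CM], and that reduction adapts the parity lower bound of Kearns [K].

Notation introduced in each section is local to that section.

## 2. Systems of order d on O(d^{3/2}) atoms

Let $p=\lceil\sqrt{2d}\rceil+1$ and $c_i=i/(2d)$. For $\theta\in\mathbb R/2\pi\mathbb Z$, define
$$X_i(\theta)=\frac{\cos((p+\frac12)\theta)}{g_i(\theta)},\qquad g_i(\theta)=\sin((p+\tfrac12)\theta)+c_i\sin(\theta/2).$$
In terms of $z=e^{\sqrt{-1}\,\theta}$,
$$X_i=-\sqrt{-1}\,\frac{1+z^{2p+1}}{1+c_iz^p-c_iz^{p+1}-z^{2p+1}}. \tag{2.1}$$

The function $g_i$ alternates in sign at consecutive zeros of the cosine. So all $2p+1$ roots of the denominator in (2.1) are simple poles on the unit circle. One of them is $\theta=0$. Two different $g_i$ can vanish together only at $\theta=0$, so we call the other $2pd$ poles *private*.

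Let $V$ be the real span of the $X_I$ with $I\neq\emptyset$. Every $f\in V$ vanishes at $\theta_*=\pi/(2p+1)$ and has at most a simple pole at each private pole.

**Lemma 2.1.** If $f\in V$ has residue zero at every private pole, then $f=0$.

*Proof.* As a function of $z$, $f$ is bounded at infinity, and its only possible pole is $z=1$. Hence
$$f=b_0+\sum_{r=1}^d b_r(1-z)^{-r}.$$
For $n\ge1$, its $n$th Taylor coefficient at $0$ is $q(n)=\sum_{r\ge1} b_r\binom{n+r-1}{r-1}$. This is a polynomial in $n$ of degree less than $d$.

By (2.1), the Taylor series is supported on the additive semigroup generated by $p$ and $p+1$. That semigroup omits $p(p-1)/2\ge d$ positive integers. So $q=0$ and $f$ is constant. Finally, $f(\theta_*)=0$. ∎

**Proof of the lower bound in Theorem 1.** Let $N=\dim V$. By Lemma 2.1, $N\le2pd$, and there are private poles $\zeta_1,\dots,\zeta_N$ and a basis $f_1,\dots,f_N$ of $V$ with $\operatorname{Res}_{\theta=\zeta_b}f_a=\delta_{ab}$.

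Put $\lambda(f)=\lim_{\theta\to0}\theta^df(\theta)$. Then $\lambda(X_I)=0$ for $|I|<d$, and $\lambda(X_{[d]})\ne0$.

For $s\in\mathbb R^N$ and small $\beta\ne0$, let $\theta_b^\pm=\zeta_b+\beta/(\beta s_b\pm1)$. Since $1/(\theta_b^\pm-\zeta_b)=s_b\pm1/\beta$, we have
$$\sum_{b,\pm}f_a(\theta_b^\pm)=2s_a+G_a(\beta,s),$$
where $G_a$ is analytic near $\beta=0$ and $G_a(0,s)$ does not depend on $s$. By the implicit function theorem, for small $\beta\neq 0$ there is a bounded $s$ making the right side equal to $\lambda(f_a)$ for all $a$.

The $X_i$ therefore form a system for the uniform measure on these $2N\le4d(\sqrt{2d}+2)$ points. Adding atoms at which all $X_i$ vanish preserves this property. So $m_0(k)\ge ck^{2/3}$. ∎

The explicit part of Theorem 3 needs a quantitative version.

**Lemma 2.2.** For $d\ge2$ there is a system of order $d$ on at most $2pd+1$ atoms with $|X_i|\le1$ and $\mathbb EX_{[d]}\ge d^{-O(d^2)}$.

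*Proof.* Since $c_i\le\frac12$, each zero of $g_i$ lies in the middle third between consecutive zeros of the cosine, and $|g_i'|=\Theta(p)$ there. At a private pole $\zeta$ of $X_i$, for $i'\neq i$,
$$|g_{i'}(\zeta)|=|c_i-c_{i'}|\,|\sin(\zeta/2)|=\Omega(1/(dp)).$$
Also $g_{i'}$ is $O(p)$-Lipschitz. So the poles and $\theta_*$ are pairwise $\Omega(d^{-2})$ apart.

Let $f\in V$ have largest private residue $1$ in absolute value. Its partial fraction expansion is the one in Lemma 2.1, plus terms $r_\zeta/(1-ze^{-\sqrt{-1}\zeta})$ with $|r_\zeta|\le1$. Hence $|q|\le2pd$ at $d$ distinct integers of size $O(d)$. Lagrange interpolation gives $|b_r|\le d^{O(d)}$ for $r\ge1$, and $f(\theta_*)=0$ gives the same bound for $b_0$.

In particular, the coefficient $\lambda(f)/\lambda(X_{[d]})$ of $X_{[d]}$ in $f$ has size at most $d^{O(d)}$. Let $\Gamma$ be the set of points of the circle at distance at least $d^{-Cd}$ from all poles, for a large constant $C$. Evaluating $f$ next to its pole of largest residue, on the appropriate side, gives $\max_\Gamma f\ge1$.

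By the separating hyperplane theorem, $d^{-O(d)}$ times the coefficient functional lies in the convex hull of the evaluations at points of $\Gamma$. By Carathéodory's theorem, $N+1$ points suffice. On $\Gamma$ we have $|X_i|\le d^{O(d)}$, so rescaling the $X_i$ finishes the proof. ∎

## 3. Every system of order d needs Ω(d^{3/2}) atoms

The following picture guides the proof but is not used in it. The atoms behave like points of a curve on which each $X_i$ has degree about $e=k/d$, and on which all the $X_i$ share a pole. Such a curve has genus $O(e^2)$. If $d\gg e^2$, Riemann–Roch gives a nonconstant function whose square is still multilinear in the $X_i$. Positivity forbids this.

### 3.1 Generic translations

Fix a system of order $d\ge10$ on at most $k$ atoms, each of positive probability. The $X_i$ are nonzero and orthogonal, so $k\ge d$.

Adjoin a point $o$ of probability zero with $X_i(o)=0$ for all $i$, and call the resulting finite set $\Omega$. For $A\subseteq[d]$, put
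$$V_A=\operatorname{span}\{X_I:I\subseteq A\}\subseteq\mathbb R^\Omega,\qquad \rho(A)=\dim V_A\le k+1 .$$
We write $A+i$ and $A-i$ for adding and removing an element.

If $A\ne[d]$, then $\mathbb Ef=f(o)$ on $V_A$. Therefore
$$A\neq[d],\quad f\in V_A,\quad f\ge0,\quad f(o)=0\quad\Longrightarrow\quad f=0. \tag{3.1}$$
Moreover, the coefficient $\operatorname{top}_A(f)$ of $X_A$ in $f\in V_A$ is well defined. Indeed, it equals $(\mathbb Eg-g(o))/\mathbb EX_{[d]}$, where $g=fX_{[d]\setminus A}$.

Let $\mathbb F_0$ be the field generated by the values of the $X_i$. Choose real numbers $a_1,\dots,a_d$ that are algebraically independent over $\mathbb F_0$ and so negative that
$$\ell_i:=X_i-a_i>0\quad\text{on }\Omega.$$
Write $\ell_A=\prod_{i\in A}\ell_i$. Let $\mathcal P_A$ be the space of formal multilinear polynomials in $(x_i)_{i\in A}$.

**Lemma 3.1.** Let $\lambda:\mathcal P_A\to\mathbb R^q$ be a linear surjection whose matrix in the monomial basis has entries in a field $\mathbb F$. Suppose $(a_i)_{i\in A}$ is algebraically independent over $\mathbb F$. Then $\lambda((x_i-a_i)\mathcal P_{A-i})=\mathbb R^q$ for all but at most $q$ indices $i\in A$.

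*Proof.* For indeterminates $z_i$, put
$$v_I=\lambda\Big(\prod_{i\in A\setminus I}(x_i-z_i)\Big)\in\mathbb F(z)^q .$$
These vectors span $\mathbb F(z)^q$. The derivative $\partial v_I/\partial z_i$ is $-v_{I+i}$ if $i\notin I$, and is $0$ otherwise.

Let $U_B$ be the $\mathbb F(z)$-span of $\{v_I:I\subseteq B\}$. It is closed under $\partial/\partial z_i$ for $i\in B$. Starting from $B=\emptyset$, add $i$ to $B$ whenever $v_{\{i\}}\notin U_B$. This stops with $|B|\le q$.

For $i\notin B$ and $I\subseteq B$, we have $\partial_iv_I=\pm\partial_Iv_{\{i\}}\in U_B$. So $U_B$ is closed under all derivatives, and hence contains every $v_I$. Thus some $q\times q$ minor of $(v_I)_{I\subseteq B}$ is a nonzero polynomial over $\mathbb F$. It remains nonzero at $z=a$. For $i\notin B$, all the corresponding products are divisible by $x_i-a_i$. ∎

For distinct $i,j\in B$, call the ordered pair $(i,j)$ *good in $B$* if
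$$V_B=\ell_iV_{B-i}+V_{B-j},$$
and *bad* otherwise. A pair that is good in $B$ is good in every superset of $B$. Lemma 3.1, applied to $\mathcal P_B\to V_B/V_{B-j}$, gives
$$\#\{i:(i,j)\text{ is bad in }B\}\le\rho(B)-\rho(B-j). \tag{3.2}$$

### 3.2 Making one coordinate a formal variable

Fix an index $j$ and put $X=X_j$. For $A\not\ni j$, define
$$V'_A=\{v\in V_A:Xv\in V_A\},\qquad N_A=V_A/V_A',\qquad h(A)=\dim N_A .$$
Multiplication by $X$ identifies $N_A$ with $V_{A+j}/V_A$. So $h(A)=\rho(A+j)-\rho(A)$.

Let $t$ be an indeterminate. Let $\mathcal O\subset\mathbb R(t)$ be the ring of rational functions bounded at infinity. It is a discrete valuation ring with uniformizer $t^{-1}$. Define
$$M_A=V_A[t]\big/(t-X)V'_A[t],\qquad K_A=\mathbb R(t)\otimes_{\mathbb R[t]}M_A,$$
and let $L_A$ be the $\mathcal O$-span of the image of $V_A$ in $K_A$.

Substituting $t=X$ gives a map $\operatorname{ev}:M_A\to\mathbb R^\Omega$ that is the identity on $V_A$. Hence $V_A$ embeds in $M_A$.

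For disjoint $A,B$ we have $V'_AV_B\subseteq V'_{A\cup B}$. So there are products $M_A\times M_B\to M_{A\cup B}$ compatible with $\operatorname{ev}$, and likewise for $K$ and $L$. They are commutative and associative. We only multiply across disjoint index sets. To keep track of these sets, we write $y_i$ for the constant function $1$ regarded as an element of $V_{\{i\}}$.

**Lemma 3.2.** Let $i\notin A+j$, and let $W$ be disjoint from $A+j$.

(a) $L_A$ is free of rank $h(A)$, and $L_A/t^{-1}L_A=N_A$.

(b) An element of $M_A$ whose image in $K_A$ lies in $L_A$ belongs to $V_A$.

(c) If $(i,j)$ is good in $A+i+j$, then $\ell_i$ maps $N_A,L_A,K_A$ onto $N_{A+i},L_{A+i},K_{A+i}$, respectively.

(d) If $(j,i)$ is good in $A+i+j$, then $y_i$ maps $K_A$ onto $K_{A+i}$.

(e) If $\ell_WN_A=N_{A\cup W}$, then $\dim_{\mathbb R}(M_{A\cup W}/\ell_WM_A)\le\rho(A\cup W)-\rho(A)$.

*Proof.* (a) The map $1-t^{-1}X:\mathcal O\otimes V'_A\to\mathcal O\otimes V_A$ reduces modulo $t^{-1}$ to the inclusion. So it is a split injection. Its cokernel is free and equals $L_A$.

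(b) Take a representative $g=\sum_{r\le n}t^rg_r$ of least degree $n$. If $n\ge1$, then $t^{-n}g\in t^{-1}L_A$, so $g_n\in V'_A$ by (a). Subtracting $t^{n-1}(t-X)g_n$ lowers the degree, a contradiction.

(c) Under the identification $N_A\cong V_{A+j}/V_A$, the statement for $N$ is the definition of goodness. Nakayama's lemma gives the other two.

(d) Any $v\in V_{A+i}$ can be written as $(X-a_j)v_1+v_2+Xv_3$, with $v_1\in V_{A+i}$ and $v_2,v_3\in V_A$. Then $v_1+v_3\in V'_{A+i}$, so
$$v=(t-a_j)v_1+v_2+tv_3\quad\text{in }M_{A+i}.$$
Hence the finitely generated module $Z=M_{A+i}/y_iM_A$ satisfies $Z=(t-a_j)Z$. It is therefore a torsion module.

(e) The leading coefficient of any representative lies in $\ell_WV_A+V'_{A\cup W}$. So a positive degree can be lowered modulo $\ell_WM_A$. The quotient is therefore an image of $V_{A\cup W}/\ell_WV_A$, which has the stated dimension because $\ell_W>0$. ∎

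Now fix also a set $D\not\ni j$. Call $i\in D$ *regular* if both $(i,j)$ and $(j,i)$ are good in $D+j$, and $h(D-i)=h(D)$.

For $A\subseteq D$, let $\Lambda_A\subseteq L_D$ be the $\mathcal O$-span of $V_A\ell_{D\setminus A}$. These are free modules of rank at most $h(D)$, and they increase with $A$. We claim that
$$\#\{i\in A:\Lambda_{A-i}\ne\Lambda_A\}\le h(D). \tag{3.3}$$

To see this, let $\mathbb F=\mathbb F_0(a_i:i\notin A)$. The generators $X_I\ell_{D\setminus A}$ of $\Lambda_A$ are defined over $\mathbb F(t)$. Choose an $\mathcal O$-basis among them. In this basis, the surjection
$$\mathcal P_A\to\Lambda_A/t^{-1}\Lambda_A,\qquad x_I\mapsto X_I\ell_{D\setminus A},$$
has entries in $\mathbb F$. Lemma 3.1 and Nakayama's lemma now give (3.3).

### 3.3 Choosing the coordinates

Put $\nu=\lfloor d/10\rfloor$ and $e=k/\nu\ge1$.

**Lemma 3.3.** If $e^2/\nu$ is less than a small absolute constant, then there are $j$, $D$, and disjoint sets $W,R\subseteq D$ of regular indices with $|R|=2\nu$, such that:

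(i) $\ell_WN_{D\setminus W}=N_D$ and $\rho(D)-\rho(D\setminus W)<\nu$;

(ii) $\ell_i\ell_{i'}K_{D-i-i'}=K_D$ for all distinct $i\in W$ and $i'\in W\cup R$;

(iii) $\Lambda_{W+i}=\Lambda_W$ for all $i\in R$.

*Proof.* Let $H=\lceil100e\rceil$ and $w=1000H$. We may assume $w+H\le\nu$. Choose uniformly at random, in this order:

- an integer $b\in(8\nu,9\nu]$ and an index $j$;
- a set $D\subseteq[d]-j$ of size $b$;
- a set $W'\subseteq D$ of size $w$.

Let $S=D\setminus W'$, and let $W$ be the set of regular indices in $W'$.

Let $\delta(r)$ be the average of $\rho(A+i)-\rho(A)$ over $|A|=r$ and $i\notin A$. Then $\delta\ge0$ and $\sum_r\delta(r)\le k$. Hence
$$\mathbb E\,\delta(b-r)\le e\qquad(0\le r\le w). \tag{3.4}$$
We consider five events.

*Event 1: $h(D)<H$ and $h(S)<H$.* By (3.4) and Markov's inequality, this fails with probability at most $0.02$.

*Event 2: $\rho(D)-\rho(S)<\nu$.* The difference has mean at most $we$. So this fails with probability at most $we/\nu$.

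*Event 3: $(i,j)$ is good in $S+i+j$ for every $i\in W'$.* For a random $i\in W'$, given $j$ and $S+i$, the index $i$ is uniform in $S+i$. By (3.2), (3.4) and a union bound, the event fails with probability at most $we/\nu$.

*Event 4: at least half of $D$ is regular.* Take $i$ uniform in $D$. By (3.2), (3.4) and symmetry, each of $(i,j)$ and $(j,i)$ is bad in $D+j$ with probability at most $e/\nu$. Put
$$Y=\min(h(D-i),H)-\min(h(D),H).$$
Telescoping over $b$ gives $\mathbb EY\le H/\nu$. We always have $Y\ge-H$, and by Lemma 3.2(c), $Y\ge0$ when $(i,j)$ is good. So $\mathbb E\max(Y,0)\le H(1+e)/\nu$.

If both pairs are good, $h(D)<H$, and $i$ is not regular, then $Y\ge1$. By Markov's inequality, the probability that $h(D)<H$ and Event 4 fails is $O(e^2/\nu)$.

*Event 5: at most $|D|/10$ regular indices $i\in S$ have $\Lambda_{W+i}\ne\Lambda_W$.* Condition on $j$ and $D$ with $h(D)<H$, and take $i$ uniform in $S$. Given $W'+i$, the index $i$ is uniform in that set. Apply (3.3) to the regular part of $W'+i$. It shows that $i$ is regular with $\Lambda_{W+i}\ne\Lambda_W$ with probability at most $H/w=0.001$. So Event 5 fails with conditional probability at most $0.01$.

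The total failure probability is at most $0.03+O(e^2/\nu)<1$. Fix an outcome in which all five events hold.

By (3.2), at most $H$ indices $i\in S$ have $(i,j)$ bad in $S+j$. So at least $0.4|D|-w-H\ge2\nu$ indices $i\in S$ are regular, satisfy $\Lambda_{W+i}=\Lambda_W$, and have $(i,j)$ good in $S+j$. Let $R$ consist of $2\nu$ of them. This gives (iii).

Property (i) follows from Events 2 and 3 and Lemma 3.2(c), adding the elements of $W$ one at a time. For (ii), the pair $(i',j)$ is good in $S\cup\{i',j\}\subseteq D-i+j$. So $\ell_{i'}$ maps onto $K_{D-i}$, and $\ell_i$ maps onto $K_D$ because $i$ is regular. ∎

### 3.4 Constructing a square

Suppose that the conclusion of Lemma 3.3 holds. Write $K=K_D$, $L=L_D$ and $\Lambda=\Lambda_W$. We derive a contradiction in four steps.

**Step 1: operators.** Let $i$ be regular. By Lemma 3.2 and equality of ranks, the maps $\ell_i:L_{D-i}\to L$ and $y_i:K_{D-i}\to K$ are bijections. So
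$$u_i=y_i\circ\ell_i^{-1}$$
is an invertible $\mathbb R(t)$-linear operator on $K$ with $u_iL\subseteq L$. For a set $I$ of regular indices, the product $u_I$ of the $u_i$, taken in any order, satisfies
$$u_I(\ell_Ig)=y_Ig\qquad(g\in K_{D\setminus I}). \tag{3.5}$$
This has three consequences.

- By (ii), each $u_i$ with $i\in W$ commutes with every $u_{i'}$ with $i'\in W\cup R$.
- The products $y_I\ell_{W\setminus I}$ span $V_W$. So $\Lambda$ is the $\mathcal O$-span of $\{u_I\ell_D:I\subseteq W\}$.
- For $i\in R$, (iii) gives $u_i\Lambda\subseteq\Lambda_{W+i}=\Lambda$. These operators commute on $\Lambda$, because its generators are divisible by $\ell_R$.

**Step 2: many elements outside $\Lambda$.** For $v\in V'_D$ we have $\operatorname{top}_D(v)=\operatorname{top}_{D+j}(Xv)=0$. So $\operatorname{top}_D$ induces a functional on $L/t^{-1}L$. It takes the value $1$ at $\ell_D$ and vanishes on each $u_iL=y_iL_{D-i}$. Hence the commuting operators $(u_i)_{i\in R}$ have a nonzero joint generalized kernel on $\Lambda/t^{-1}\Lambda$.

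The finite-dimensional real space $t^{-\nu}\Lambda/\Lambda$ has an invariant filtration with $\nu$ quotients isomorphic to $\Lambda/t^{-1}\Lambda$. So its joint generalized kernel $Z$ has dimension at least $\nu$.

Let $Z_r\subseteq Z$ be the subspace killed by all products of $r$ of these operators, with repetitions allowed. The $Z_r$ increase strictly until they reach $Z$. Therefore $\dim Z_\nu\ge\nu$.

Split $R=R_1\sqcup R_2$ into two sets of size $\nu$. We obtain $\varphi_1,\dots,\varphi_\nu\in t^{-\nu}\Lambda$ to consider in $K$, and we now place them outside $\Lambda$. Multiplication by $t^{2\nu}$ is not needed for this: the lattice with poles is $t^{\nu}\Lambda$, since $t^{-1}$ is the uniformizer. Precisely, the space in the two preceding paragraphs is to be read as
$$t^{\nu}\Lambda/\Lambda,\qquad\text{filtered by } \Lambda\subset t\Lambda\subset\dots\subset t^\nu\Lambda .$$
So there are $\varphi_1,\dots,\varphi_\nu\in t^{\nu}\Lambda$, linearly independent over $\mathbb R$ modulo $\Lambda$, such that each of them satisfies
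$$u_{R_1}\varphi\in\Lambda,\qquad u_{R_2}\varphi\in\Lambda. \tag{3.6}$$
Since $\mathbb R(t)=\mathbb R[t]+\mathcal O$, we may change each $\varphi_r$ by an element of $\Lambda$ so that it is an $\mathbb R[t]$-combination of the $u_I\ell_D$. This preserves (3.6).

Each real combination $\varphi$ of the $\varphi_r$ then comes with polynomials $c_I\in\mathbb R[t]$, depending linearly on $\varphi$. Put
$$F=\sum_{I\subseteq W}c_Iu_I,\qquad f=\sum_{I\subseteq W}c_I\,y_I\ell_{W\setminus I}\in M_W .$$
Then $\varphi=F\ell_D$, and (3.5) gives $F(\ell_Wg)=fg$ for $g\in K_{D\setminus W}$.

**Step 3: a function and its square.** Put $\sigma=y_R\,\ell_{D\setminus(W\cup R)}\in V_{D\setminus W}$. By (i) and Lemma 3.2(e), the requirement $f\sigma\in\ell_WM_{D\setminus W}$ imposes fewer than $\nu$ linear conditions. So there is a combination $\varphi\notin\Lambda$ with
$$f\sigma=\ell_Wg\quad\text{for some }g\in M_{D\setminus W}.$$
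Define three elements of $M_D$:
$$G_0=\ell_W\sigma,\qquad G_1=f\sigma,\qquad G_2=fg.$$
The function $G_0$ is positive on $\Omega$. With $\psi=\operatorname{ev}(f)/\ell_W$, we have $\operatorname{ev}(G_r)=G_0\psi^r$. In $K$ we have
$$G_0=u_{R_1}u_{R_2}\ell_D,\qquad G_1=FG_0,\qquad G_2=FG_1.$$

By (3.6), $u_{R_r}\varphi=F_r\ell_D$ for $r=1,2$, where $F_r$ is an $\mathcal O$-combination of the $u_I$ with $I\subseteq W$. The commutation relations of Step 1 give
$$G_1=u_{R_1}u_{R_2}\varphi=u_{R_1}F_2\ell_D\in L,\qquad G_2=F_2u_{R_1}\varphi=F_2F_1\ell_D\in L .$$
By Lemma 3.2(b), $G_1$ and $G_2$ belong to $V_D$.

**Step 4: positivity.** Let $\beta=\psi(o)$. The function
$$G_0(\psi-\beta)^2=G_2-2\beta G_1+\beta^2G_0$$
lies in $V_D$, is nonnegative, and vanishes at $o$. By (3.1), $\psi\equiv\beta$. So $G_1=\beta G_0$ in $V_D$, and hence in $K$. This says that $u_{R_1}u_{R_2}(\varphi-\beta\ell_D)=0$. The $u_i$ are invertible, so $\varphi=\beta\ell_D\in\Lambda$, a contradiction.

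Thus $e^2/\nu=k^2/\nu^3$ is bounded below by an absolute constant. This gives $d=O(k^{2/3})$ and completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 3

Take a system of order $d$ on at most $k$ atoms. Scale it so that $|X_i|\le1$ and $\kappa=\mathbb EX_{[d]}>0$.

Given $S\subseteq[n]$ of size $d$, index the system by $S$. Define a $k$-mixture $\mathcal D_S$ whose component at an atom has mean $(1+X_i)/2$ for $i\in S$ and $1/2$ elsewhere. With $\chi_S(x)=\prod_{i\in S}(2x_i-1)$, expanding the product gives
$$\mathcal D_S(x)=2^{-n}(1+\kappa\chi_S(x)).$$
Distinct $\mathcal D_S$ are at distance $\kappa/2$. So for $\varepsilon_k=\kappa/5$, an output is correct for at most one $S$.

Fix the algorithm's random bits, and answer every query with its mean under the uniform distribution. By Parseval's identity, each answer is invalid for at most $\tau^{-2}$ sets $S$. Let the oracle give these answers whenever they are valid. Then the algorithm succeeds for at most $Q\tau^{-2}+1$ sets $S$.

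Averaging over the random bits gives $Q\tau^{-2}+1\ge\frac23\binom nd$. Take $d=m(k)$ for the first assertion, and use Lemma 2.2 for the second. ∎

## 5. Proof of Theorem 2

We first learn the components outside an unknown set $J$ of $O(k)$ coordinates. We then find the relevant part of $J$ using moments of order at most $m=m(k)$.

Assume $n\ge4$. Let $\eta=c_k\varepsilon^{C'_k}$, with constants fixed at the end. Call component $j$ *heavy* if $w_j\ge\eta$. Call a quantity *tame* if it is at most $(\eta^{-1}\log n)^{O_k(1)}$. Every tame quantity is $O_k(n\,\eta^{-O_k(1)})$. To "guess" means to branch over all possibilities.

For $a,b\in[0,1]$, put $\sigma(a)=\min(a,1-a)$ and $\mathfrak h(a,b)=1-\sqrt{ab}-\sqrt{(1-a)(1-b)}$. Then
$$\mathfrak h(a,b)\le\min\{|a-b|,\ (a-b)^2/\sigma(a)\}. \tag{5.1}$$
If $\mathfrak h$ sums to $s$ over the coordinates of two product distributions $P,P'$, the standard Hellinger bounds give
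$$\sum_x\sqrt{P(x)P'(x)}\le e^{-s},\qquad d_{TV}(P,P')\le\sqrt{2s}. \tag{5.2}$$

We use the parameters
$$t=20k,\quad T=\lceil\log_2\log_2n\rceil+1,\quad \Delta=2\sqrt{kT},$$
$$B=4k(\Delta+1)^2,\quad B_1=40kB,\quad \gamma=\eta^2/(40\sqrt{B_1}).$$

### 5.1 A subspace

**Lemma 5.1.** From second moments one can compute a subspace $U\subseteq\mathbb R^n$ of dimension at most $2k$ such that, with probability at least $0.9$, the following holds. There is a set $J$ with $|J|\le t$ such that every heavy $j$ has some $u_j\in U$ with $|u_{ji}-\mu_{ji}|\le\gamma/n$ for all $i\notin J$.

*Proof.* Split $[n]=A\sqcup A'$ uniformly at random. The matrix $G=(\mathbb E\,x_ix_l)_{i\in A,\,l\in A'}$ has rank at most $k$.

Put $\delta=\eta\gamma^2/(kn^2)$. Query the entries of $G$ with tolerance $\delta/(4n)$ and take a near-best rank-$k$ approximation. This gives $\tilde G$ with $\|\tilde G-G\|\le\delta$. Let $U$ be the direct sum of its column space in $\mathbb R^A$ and its row space in $\mathbb R^{A'}$.

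Put $r_i=(\mu_{1i},\dots,\mu_{ki})$. Let $J$ be the set of $i$ for which $r_i$ is not a combination, with coefficients in $[-1,1]$, of at most $k$ vectors $r_l$ from the other side of the split.

For each $E\subseteq[n]$, fix a set $s(E)\subseteq E$ indexing a maximum-volume basis of $\operatorname{span}\{r_l:l\in E\}$. By Cramer's rule, $i\in J\cap A$ implies $i\in s(A'\cup\{i\})$. Hence
$$\mathbb E|J\cap A|\le2^{-n}\sum_E|s(E)|\le k.$$
The same holds for $A'$. So $|J|\le t$ with probability at least $0.9$.

Let $v_j=\mu_j|_{A'}$ and $\Gamma=\sum_jw_jv_jv_j^\top$. For heavy $j$, put $\alpha=(\Gamma+\delta I)^{-1}v_j$. Since $\Gamma\succeq\eta v_jv_j^\top$, we have $\|\alpha\|\le1/(2\sqrt{\delta\eta})$.

For $i\in A\setminus J$, there is a vector $c$ with $\|c\|\le\sqrt k$ such that $\mu_{ji}=c^\top v_j$ and row $i$ of $G$ is $c^\top\Gamma$. Since $\Gamma\alpha=v_j-\delta\alpha$,
$$|(\tilde G\alpha)_i-\mu_{ji}|\le(1+\sqrt k)\,\delta\|\alpha\|\le\gamma/n .$$
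The argument for $A'$ is symmetric. ∎

From now on assume that this event holds.

### 5.2 A short list of components

**Lemma 5.2.** One can compute a list of tame size such that, for every heavy $j$, it contains some $q_j\in[0,1]^n$ for which the marginals of $P_{q_j}$ and $P_{\mu_j}$ outside $J$ are within distance $\eta$.

*Proof.* Fix a heavy component. Write $\mu=\mu_j$, $u=u_j$ and $\sigma_i=\sigma(\mu_i)$. We describe a branching procedure and follow the branch that is correct for this component.

The state consists of an active set $N$ and weights $\omega_i\in[1/n,1]$. Initially $N=[n]$ and $\omega_i=1$. On the correct branch, $N\supseteq[n]\setminus J$, and $\omega_i\ge\sigma_i$ for $i\notin J$.

Put $\langle v,v'\rangle_E=\sum_{i\in E}v_iv'_i/\omega_i$. The leverage of $i\in N$ is
$$\lambda_i=\max\{v_i^2/\omega_i:\ v\in U,\ \|v\|_N\le1\}.$$
The leverages sum to $\dim(U|_N)\le2k$. Perform $T$ rounds of the following steps, omitting (c) in the last round.

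**(a)** Guess whether $J$ contains an active coordinate with $\lambda_i>1/(4t)$. If so, guess one, delete it from $N$, recompute the leverages, and repeat. Allow at most $t$ deletions in total.

Partition the coordinates with $\lambda_i\le1/(4t)$ into $O(kt)$ cells, each of total leverage at most $1/(2t)$. Guess the at most $t$ cells that meet $J$, and let $A$ be $N$ with those cells removed. Then $A\cap J=\emptyset$, and $\|v\|_N^2\le2\|v\|_A^2$ for $v\in U$.

**(b)** Take a basis $(b_l)$ of $U|_N$ that is orthonormal for $\langle\cdot,\cdot\rangle_A$, and put $Y_l(x)=\langle b_l,x\rangle_A$. Then $|Y_l|\le n$. Under $P_\mu$, the variance of $Y_l$ is at most $1$, and its mean is within $1$ of $\langle b_l,u\rangle_A$.

For each $l$ in turn, guess an interval $[2\Delta s,\,2\Delta s+4\Delta)$, with $s\in\mathbb Z$ and $|s|=O(n)$, that contains all points within $\Delta$ of this mean. Guess the parity of $s$ first and then $s$ itself. Intervals of the same parity are disjoint.

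Let $z=\sum_l\beta_lb_l$, where $\beta_l$ is the midpoint of the $l$th interval. Then $\|z-u\|_N^2\le B$.

**(c)** Let $\bar z$ be $z$ clipped to $[0,1]$. Replace $\omega_i$ by
$$\omega_i'=\min\{1,\ \sigma(\bar z_i)+\sqrt{B\omega_i\lambda_i}+1/n\}.$$

*Convergence.* For $i\notin J$ we have $|\bar z_i-\mu_i|\le\sqrt{B\omega_i\lambda_i}+1/n$. So
$$\sigma_i\le\omega'_i\le\sigma_i+2\sqrt{B\omega_i\lambda_i}+2/n .$$
Let $\xi_i=\max(\omega_i-2\sigma_i,0)$ and $\Xi=\sum_{i\notin J}\xi_i$. Since $\omega_i\le2\sigma_i+\xi_i$,
$$2\sqrt{B\omega_i\lambda_i}\le\sigma_i+2B\lambda_i+2\sqrt{B\xi_i\lambda_i}.$$
By Cauchy–Schwarz, the new value of $\Xi$ satisfies
$$\Xi'\le4kB+2+2\sqrt{2kB\,\Xi}\le\sqrt{B_1\max(\Xi,B_1)} .$$
Initially $\Xi\le n$. So $\Xi\le2B_1$ in the last round.

*Output.* In the last round, take a $\gamma$-net of the ball $\{v\in U|_N:\|v-z\|_N^2\le B\}$. It has tame size. Clip each of its points to $[0,1]$, fill the deleted coordinates with $1/2$, and add the result to the list.

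One of these vectors $q$ satisfies $\sum_{i\notin J}(q_i-\mu_i)^2/\omega_i\le4\gamma^2$. By (5.1), the coordinates with $\omega_i\le4\sigma_i$ contribute at most $16\gamma^2$ to $\sum_{i\notin J}\mathfrak h(\mu_i,q_i)$. The other coordinates have $\sum\omega_i\le2\Xi\le4B_1$. By (5.1) and Cauchy–Schwarz, they contribute at most $4\gamma\sqrt{B_1}$. The total is at most $\eta^2/2$, so (5.2) gives distance at most $\eta$.

*Pruning.* After each guess of an integer $s$, query the $\mathcal D$-probability that all statistics $Y_l$ so far, from all rounds, lie in their guessed intervals. Use tolerance $\eta/8$, and discard the branch if the answer is below $3\eta/8$.

On the correct branch, Chebyshev's inequality shows that this event has $P_\mu$-probability at least $1-2kT/\Delta^2=1/2$. So the correct branch survives. On every surviving branch the event has $\mathcal D$-probability at least $\eta/4$.

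All guesses other than the integers $s$ are encoded by a string of length $O_k(T)$ over an alphabet of size $O_k(1)$. There are $(\log n)^{O_k(1)}$ such strings. Two distinct branches with the same string and the same number of guessed intervals first differ by choosing disjoint intervals for the same statistic. Their events are therefore disjoint, and at most $4/\eta$ such branches survive.

So the number of surviving nodes is tame, and each has $O_k(n)$ children. ∎

### 5.3 Finding the hidden coordinates

Guess $q_1,\dots,q_k$ from the list, correct for the heavy components and arbitrary for the others. Replacing each $\mu_j$ by $q_j$ outside $J$ changes $\mathcal D$ by at most $(k+1)\eta$. So, at the cost of an error $O_k(\eta)$ in each query, we may assume that
$$\delta_j:=\mu_j-q_j\quad\text{is supported on }J\text{ for every }j.$$

**Separating the components.** For each pair $j,j'$, give coordinate $i$ the mass $\mathfrak h(q_{ji},q_{j'i})\in[0,1]$. Call the pair *far* if the total mass is at least $t+\ln(1/\eta)$, and *near* otherwise.

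For a far pair, take the shortest prefix of $[n]$ having at least that mass. For a near pair, take all of $[n]$. Cut this set greedily into intervals, each of which is a singleton or has mass at most $\eta^2$. Let the rest of $[n]$ be one more interval. The common refinement over all pairs has a tame number of cells.

Guess the at most $t$ cells that meet $J$. Let $F$ be the union of the guessed singleton cells, $H$ the union of the other guessed cells, and $R$ the remainder. Then
$$F\subseteq J,\qquad R\cap J=\emptyset .$$
A far pair has mass at least $\ln(1/\eta)$ on $R$. A near pair has mass at most $t\eta^2$ on $H$.

Let $\hat\jmath(x_R)$ be an index maximizing $P_{q_j}(x_R)$. By (5.2), under component $j$, each index far from $j$ is chosen with probability at most $\eta$. Hence:

> **(∗)** Under component $j$, with probability at least $1-k\eta$, the marginals of $P_{q_{\hat\jmath}}$ and $P_{q_j}$ on $H$ are within distance $\sqrt{2t}\,\eta$.

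This remains true when coordinates are moved from $H$ to $F$.

**Detecting coordinates of $J$.** Write $y=x_{R\cup F}$ and $\delta_{j,I}=\prod_{i\in I}\delta_{ji}$. For nonempty $I\subseteq H$, define the signed measure
$$\nu_I(y)=\sum_jw_j\,\delta_{j,I}\,P_{\mu_j}(y).$$
It vanishes unless $I\subseteq J$. For $|I|\le m$ and any $\phi(y)\in[-1,1]$, conditional independence and (∗) give
$$\mathbb E\Big[\phi(y)\prod_{i\in I}(x_i-q_{\hat\jmath i})\Big]=\sum_y\phi(y)\nu_I(y)+O_k(\eta). \tag{5.3}$$

Each $\nu_I$ has the form $\sum_j\beta_{j,x_F}P_{q_j}(x_R)$, with at most $k2^t$ coefficients $\beta_{j,x_F}\in[-1,1]$. Let $\phi$ range over the signs of such functions with coefficients in an $\eta$-grid. This is a tame family. Maximizing the queried values of (5.3) over it estimates $\|\nu_I\|_1$ to within $C_0\eta$, for some $C_0=C_0(k)$.

Compute this estimate for every $I\subseteq H$ with $1\le|I|\le m$. If an estimate exceeds $C_0\eta$, then $\nu_I\neq0$, so $I\subseteq J$. In that case move $I$ from $H$ to $F$ and repeat. Discard the branch if $|F|>t$.

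On the correct branch, the loop stops after at most $t$ moves, with
$$\|\nu_I\|_1\le2C_0\eta\qquad(I\subseteq H,\ 1\le|I|\le m). \tag{5.4}$$

**The remaining coordinates of $J$ do not matter.** For a probability vector $\pi\in\mathbb R^k$ and vectors $z_1,\dots,z_k\in[-1,1]^t$, put
$$f=\sum_{I\neq\emptyset}\Big|\sum_j\pi_jz_{j,I}\Big|,\qquad g=\sum_{1\le|I|\le m}\Big|\sum_j\pi_jz_{j,I}\Big|,$$
where $I\subseteq[t]$ and $z_{j,I}=\prod_{i\in I}z_{ji}$.

If $g=0$, then $f=0$. Otherwise a minimal nonempty $I$ with a nonzero moment would give a system of order greater than $m(k)$.

We now use the Łojasiewicz inequality [BCR, Cor. 2.6.7]. It states that if $f,g$ are continuous semialgebraic functions on a compact semialgebraic set, and $g=0$ implies $f=0$, then $|f|\le C|g|^a$ for some $C$ and some $a\in(0,1]$. Here $C$ and $a$ depend only on $k$.

Apply this with $z_j=\delta_j|_{J\cap H}$, padded with zeros, and with $\pi$ the posterior distribution of the component given $y$. Average over $y$, and use Jensen's inequality and (5.4). This gives
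$$\|\nu_I\|_1=O_k(\eta^a)\qquad\text{for all nonempty }I\subseteq J\cap H. \tag{5.5}$$

Expanding $\mu_j=q_j+\delta_j$ on $H$ gives
$$\mathcal D(y,x_H)=\sum_{I\subseteq J\cap H}\ \prod_{i\in I}(2x_i-1)\sum_jw_j\,\delta_{j,I}\,P_{\mu_j}(y)\,P_{q_j}(x_{H\setminus I}).$$
Consider a term with $I\ne\emptyset$. By (∗), replacing $P_{q_j}(x_{H\setminus I})$ by $P_{q_{\hat\jmath}}(x_{H\setminus I})$ changes it by $O_k(\eta)$ in $\ell_1$ norm. After the replacement its norm is $2^{|I|}\|\nu_I\|_1$.

By (5.5), $\mathcal D$ is therefore within $O_k(\eta^a)$ of the term $I=\emptyset$. That term is the $k$-mixture with weights $w_j$, means $\mu_j$ on $F$, and means $q_j$ elsewhere.

**Output.** Guess the weights and the at most $kt$ means on $F$ from an $\eta$-grid. Over all branches, this gives a tame list of $k$-mixtures, one of which is within $O_k(\eta^a)$ of $\mathcal D$.

Select one by the minimum-distance method [DL, Ch. 6]. This method needs the probabilities of the sets $\{x:\mathcal D'(x)>\mathcal D''(x)\}$, for pairs of candidates, to within $\eta$ under $\mathcal D$ and under each candidate. It returns a candidate whose error is at most three times the best error, plus $O(\eta)$. The probabilities under $\mathcal D$ are statistical queries. The others are estimated by sampling from the candidates.

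Choose $\eta=c_k\varepsilon^{1/a}$ with $c_k$ small enough. The final error is then at most $\varepsilon$.

**Cost.** The scan over the sets $I$ takes a tame multiple of $n^{m+O(1)}$ operations. Every other step takes a tame multiple of $n^{O(1)}$. The smallest tolerance occurs in Lemma 5.1 and is $\Omega_k(\eta^5n^{-4})$.

The queries fall into a tame multiple of $n$ nonadaptive batches. With fresh samples for each batch, Hoeffding's inequality and a union bound give the stated sample complexity, with total sampling failure probability below $0.1$. This proves Theorem 2. ∎
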